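\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\def\ot{\otimes}
\def\F{\mathbb{F}}
\def\Q{\mathbb{Q}}
\def\C{\mathbb{C}}
\def\Sy{\mathcal{S}}
\def\ve{\varepsilon}
\def\act{\triangleright}
\def\tr{\operatorname{tr}}
\def\Cb{\overline{C}}
\def\Nb{\overline{N}}

\begin{document}
\title{Free loops in the cohomology of configuration spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a simply connected finite complex $X$, each homology group of the free loop space, modulo constant loops, is a natural direct summand of the Borel--Moore homology of the configuration space $F(X,n)$ for large $n$. The same splitting shows that a closed oriented manifold is formal if and only if the Kri\v{z} model computes the Betti numbers of all its configuration spaces, and that the mapping class group of a closed surface acts faithfully on the rational cohomology of these spaces.
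\end{abstract}
\maketitle

\section{Introduction}

Let $F(X,n)=X^n\setminus D_n$ be the ordered configuration space of a space $X$, where $D_n$ is the union of the diagonals $\{x_i=x_j\}$. We number the points from $0$ to $n-1$.

Let us recall the Kri\v{z} model $E(M,n)$ of a connected closed oriented smooth manifold $M$ of dimension $d\geq2$. It is generated over $H^*(M;\Q)^{\ot n}$ by elements $G_{ij}=(-1)^dG_{ji}$ of degree $d-1$, subject to
$$G_{ij}^2=0,\qquad p_i^*(x)G_{ij}=p_j^*(x)G_{ij},\qquad G_{ij}G_{jk}+G_{jk}G_{ki}+G_{ki}G_{ij}=0.$$
The differential sends $G_{ij}$ to the class of the corresponding diagonal. We write $E_q^k$ for the part of total degree $k$ with $q$ factors $G_{ij}$.

For smooth projective varieties this algebra computes $H^*(F(M,n);\Q)$, by Kri\v{z} \cite{K} and Totaro \cite{T}, following Fulton--MacPherson \cite{FM}. It gives the Betti numbers for every formal $M$ \cite{BG,FT}; see \cite{LS,Id} for models without this hypothesis. F\'elix and Thomas \cite{FT} found triple Massey products which make it fail for $n=4$. Ashraf, Azam and Berceanu \cite{AAB} determined the $\Sy_n$-modules $E_q^k$ and located several acyclic parts. The cohomology itself is much less understood, and it is natural to ask how much it knows about $M$. We show that it knows the homology of the free loop space.

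Let $X$ be a finite simplicial complex, $LX$ its free loop space and $X\subset LX$ the constant loops. Fix a coefficient field $\F$. For $n\geq2$, the evaluation
$$\Delta^{n-1}\times LX\to X^n,\qquad (t_1\leq\ldots\leq t_{n-1},\gamma)\mapsto(\gamma(0),\gamma(t_1),\ldots,\gamma(t_{n-1}))$$
sends the boundary of the simplex and the constant loops into $D_n$. It therefore induces
$$\iota_n:H_k(LX,X)\longrightarrow H_{k+n-1}(X^n,D_n)=H^{BM}_{k+n-1}(F(X,n)).$$
For $X=M$ the target is $H^{(d-1)n+1-k}(F(M,n))$. It is classical that loop spaces are described by the \emph{consecutive} diagonals \cite{An,Ch,J}. Our main result says that no class is lost when \emph{all} the diagonals are removed, provided that there are enough points.

\begin{theorem}\label{A}
For every field $\F$ and every $k\geq0$ there is an integer $n_0$ with the following property. For $n\geq n_0$ and every simply connected finite complex $X$, the map
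$$\F[\Sy_{n-n_0}]\ot H_k(LX,X)\longrightarrow H_{k+n-1}(X^n,D_n),\qquad \pi\ot\gamma\mapsto\pi\cdot\iota_n(\gamma),$$
has an $\Sy_{n-n_0}$-equivariant left inverse which is natural in $X$.
\end{theorem}

Here $\Sy_{n-n_0}$ permutes the last points. Note that $n_0$ does not depend on $X$. For wedges of spheres, related isotypic components were computed by Gadish and Hainaut \cite{GH}.

The summand can be recognized from the configuration spaces alone. The collision of the points $i<j$ gives a boundary map
$$\partial_{ij}:H_r(X^n,D_n)\to H_{r-1}(X^{n-1},D_{n-1}).$$
The signs of $\partial_{ij}$ and $\iota_n$ are fixed in Section \ref{s4}. For $0\leq i<j\leq m$ put
$$\nu^m_{ij}=\delta_{j,i+1}-\delta_{i,0}\,\delta_{j,m}.$$

\begin{theorem}\label{B}
For a simply connected finite complex $X$, the maps $\iota_n$ identify $H_k(LX,X)$ with the space of sequences $c_n\in H_{k+n-1}(X^n,D_n)$, $n\geq2$, such that $\partial_{01}c_2=0$ and
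$$\partial_{ij}c_n=\nu^{n-1}_{ij}c_{n-1}\qquad(n\geq3,\ 0\leq i<j\leq n-1).$$
\end{theorem}

Both theorems come from a statement about free Lie algebras. In Section \ref{s2} a counting argument shows that a free Lie algebra has an ``invariant mean'' after a substitution with nilpotent coefficients. In Section \ref{s3} we use these means to construct tensors of Lie words which behave like the arcs of a subdivided circle. In Section \ref{s4} these tensors split the truncated Hochschild complex off the complex of the configuration space. This splitting does not require simple connectivity.

In Section \ref{s5} we return to the Kri\v{z} model. Write $H=H^*(M;\Q)$, and let $HH^{p,j}(H,H)$ be the Hochschild cohomology represented by maps $H^{\ot p}\to H$ of degree $j$.

\begin{prop}\label{C}
For $p\geq1$ there is $n_0$ such that, for all $M$ and $n\geq n_0$, the row $q=n-1-p$ of the cohomology contains an $\Sy_{n-n_0}$-submodule
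$$\Q[\Sy_{n-n_0}]\ot HH^{p,j}(H,H)\subset H_q^{q(d-1)+pd+j}(E(M,n)).$$
\end{prop}

We also obtain the converse of the theorem of Kri\v{z} and Totaro.

\begin{theorem}\label{D}
For a connected closed oriented smooth manifold $M$ of dimension at least $2$, the following are equivalent:

a) $M$ is formal over $\Q$;

b) $\dim H^k(F(M,n);\Q)=\dim H^k(E(M,n))$ for all $k$ and $n$;

c) $\dim H^*(F(M,n);\Q)=\dim H^*(E(M,n))$ for infinitely many $n$.
\end{theorem}

The last section treats the closed oriented surface $\Sigma_g$. The action of mapping class groups on the homology of configuration spaces was studied in \cite{Mo,Lj,BMW}. Moriyama \cite{Mo} identified the kernels with the Johnson filtration for a surface with one boundary component, using homology relative to the diagonals and to a base point. Our statement concerns closed surfaces and ordinary cohomology.

\begin{theorem}\label{E}
Let $g\geq2$. Every nontrivial mapping class of $\Sigma_g$ acts nontrivially on $H^{n+1}(F(\Sigma_g,n);\Q)$ for all sufficiently large $n$.
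\end{theorem}

The values of $n_0$ given by the proof are very large, and we do not try to optimize them. The Kri\v{z} model has other cohomology besides the summands found here, and we do not compute it.

\section{Invariant means in the free algebra}\label{s2}

An \emph{alphabet} is a nonempty finite set $V$. We denote by $L(V)\subset T(V)$ the free Lie algebra and the free associative algebra over $\F$, and by $\ve:T(V)\to\F$ the constant term. A subscript $R$ denotes extension of scalars to a commutative $\F$-algebra $R$. A \emph{substitution} is an algebra map $\rho:T(W)\to T(V)_R$ with $\rho(W)\subset L(V)_R$.

\begin{theorem}\label{mean}
Let $W$ be an alphabet and $P\subset T(W)$ a finite dimensional subspace. There are a substitution $\rho:T(W)\to T(V)_R$ and an element $v\in T(V)_R$ such that

a) $\rho(x)v=0$ for all $x\in W$;

b) the map $p\mapsto\ve(v)\rho(p)$ is injective on $P$.

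\noindent The same holds with $v\rho(x)=0$ in place of a).
\end{theorem}

The proof compares two Hilbert series at a real point, in the manner of Golod--Shafarevich \cite{GS}. Let $g$ be the number of letters of $W$, and put $h=1/(2g)$. Take $V=\{a_1,\ldots,a_s\}$, with $s$ to be chosen, and write $T=T(V)$. For a vector space $Z$ graded by $\mathbb N^s\times\mathbb N$, define its \emph{mass}
$$|Z|=\sum_{\alpha,r}\dim Z_{\alpha,r}\cdot h^r\prod_{k=1}^s2^{-k\alpha_k}.$$
The mass of a homogeneous element is that of the line it spans. A word of multidegree $\alpha$ has degree $(\alpha,0)$, so $|T|=2^s$.

For fixed $k$, consider the Lie elements
$$[a_{i_1},[a_{i_2},\ldots[a_{i_l},a_k]\ldots]]\qquad(l\geq0,\ i_1,\ldots,i_l<k).$$
Their total mass is $2^{k-1}2^{-k}=1/2$, and each has mass at most $2^{-k}$. Choose a finite set $B_k$ of them with total mass at least $1/4$, and put $B=\bigcup_k B_k$. The next lemma is a case of Lazard elimination.

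\begin{lem}\label{laz}
For fixed $k$ and $r$, the products $b_1\cdots b_r$ with $b_i\in B_k$ are linearly independent.
\end{lem}
\begin{proof}
We have $b_i=u_ia_k+(\text{words not ending in }a_k)$, where the word $u_i$ determines $b_i$. For a word in the product, record the number of letters to the right of the last $a_k$, then to the right of the previous $a_k$, and so on. The word $u_1a_k\cdots u_ra_k$ is the only one with lexicographically smallest record, and it determines $(b_1,\ldots,b_r)$.
\end{proof}

Let $O$ be the polynomial ring on variables $\xi_{x,b}$, for $x\in W$ and $b\in B$. If $b$ has multidegree $\alpha$, then $\xi_{x,b}$ has degree $(\alpha,1)$. Thus $O=\bigotimes_kO_k$, where $O_k$ uses the variables with $b\in B_k$, and
\begin{equation}\label{Ok}
|O_k|=\prod_{b\in B_k}(1-h|b|)^{-g}\leq(1-gh/2)^{-1}=4/3.
\end{equation}
Define the substitution
$$\rho(x)=\sum_{b\in B}b\ot\xi_{x,b}.$$
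Let $O^\vee$ be the graded dual of $O$, graded so that the dual of a monomial has the same degree as the monomial. It is an $O$-module. So $\rho(x)$ acts on the left of $T\ot O^\vee$, and this action has degree $(0,-1)$. Put
$$K=\{v\in T\ot O^\vee\mid\rho(x)v=0\text{ for all }x\in W\}.$$

\begin{lem}\label{many}
The subspace $\ve(K)\subset O^\vee$ has mass at least $|O|/2$.
\end{lem}
\begin{proof}
The operators $\rho(x)$ embed the right $T$-module $Q=(T\ot O^\vee)/K$ into $(T\ot O^\vee)^g$, with degree $(0,-1)$. Hence $|Q|\leq gh\,|T|\,|O|$. A graded submodule of a free module over a free algebra is free, so $|Q|=|Q/QT_+|\cdot|T|$, where $T_+=\ker\ve$. Since $Q/QT_+=O^\vee/\ve(K)$, this quotient has mass at most $gh|O|=|O|/2$.
\end{proof}

By a \emph{coefficient} of an element of $T\ot O$ we mean its image under a linear form on $T$.

\begin{lem}\label{few}
Let $0\neq p\in T(W)$. For large $s$, some homogeneous coefficients of $\rho(p)$ generate an ideal $I\subset O$ with $|O/I|<|O|/2$.
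\end{lem}
\begin{proof}
This is clear if $p$ is a scalar. Otherwise let $\sum p_{x_1\ldots x_r}x_1\cdots x_r$ be the part of $p$ of top degree $r$. The component of $\rho(p)$ of degree $r$ in $a_k$ and degree $0$ in $a_{k+1},\ldots,a_s$ is
$$\sum_{\beta=(b_1,\ldots,b_r)\in B_k^r}b_1\cdots b_r\ot p_\beta,\qquad p_\beta=\sum p_{x_1\ldots x_r}\,\xi_{x_1,b_1}\cdots\xi_{x_r,b_r}.$$
By Lemma \ref{laz}, each $p_\beta$ is a coefficient of $\rho(p)$. Let $I_k\subset O_k$ be the ideal they generate, and let $I$ be generated by all the $I_k$.

If the $b_i$ are distinct, then $p_\beta\neq0$, and different sets $\{b_1,\ldots,b_r\}$ give polynomials with no common monomial. For $2^k\geq8r$ we obtain
$$|I_k|\geq\frac{h^r}{r!}\sum_{b_i\text{ distinct}}|b_1|\cdots|b_r|\geq\frac{h^r}{r!}\Big(\frac14-r2^{-k}\Big)^r\geq c,\qquad c=\frac{h^r}{8^r\,r!}.$$
By (\ref{Ok}), $|O_k/I_k|\leq(1-3c/4)|O_k|$ for all these $k$. The constant $c$ depends neither on $k$ nor on $s$. Therefore $|O/I|/|O|$ tends to $0$ as $s\to\infty$.
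\end{proof}

\begin{proof}[Proof of Theorem \ref{mean}]
Let $0\neq p\in P$, and choose $s$ and $I$ by Lemma \ref{few}. The linear forms in $O^\vee$ which vanish on $I$ form a space of mass $|O/I|$. By Lemma \ref{many}, there is $v\in K$ such that $\ve(v)$ does not vanish on $I$. Let $R=O\oplus O^\vee$, with $O^\vee$ an ideal of square zero. Then a) holds and $\ve(v)\rho(p)\neq0$.

Since $P$ is finite dimensional, finitely many such pairs $(\rho,v)$ give maps in b) with no common kernel. Pass to a common alphabet and to the product of the rings. For the last assertion, replace $v$ by its image under the antipode of $T(V)$. This anti-automorphism is $-1$ on $L(V)$ and preserves $\ve$.
\end{proof}

We will apply the theorem repeatedly. If $R'$ is the ring from a previous step, then b) gives an injection $P\ot R'\to T(V)_{R\ot R'}$. Thus $p\mapsto\ve(v)\rho(p)$ can be made injective on any given finite dimensional subspace of $T(W)_{R'}$.

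\section{Arcs in the free Lie algebra}\label{s3}

The adjoint action of $L(V)$ extends to an action of $T(V)$, denoted by $\act$. We use it on free Lie and associative algebras over any alphabet containing $V$, and diagonally on their tensor powers. If $e\notin V$ is a letter and $t\in T(V)_R$, then
$$t\act e=te+(\text{words not ending in }e).$$
For $\sigma\in\Sy_N$ we abbreviate $y_\sigma=y_{\sigma(1)}\cdots y_{\sigma(N)}$.

\begin{lem}\label{path}
For every $N\geq1$ there are $V$, $R$, elements $y_1,\ldots,y_N\in L(V)_R$ and $v\in T(V)_R$, and an $\F$-linear form $\Phi$ on $T(V)_R$ such that
$$[y_i,y_j]=0\ \ (|i-j|\geq2),\qquad vy_i=0\ \ (1\leq i\leq N),\qquad\Phi(\ve(v)y_\sigma)=\delta_{\sigma,1}.$$
\end{lem}
\begin{proof}
We first construct, by induction on $N$, elements $y_i$ satisfying the commutation relations and having the following form. The alphabet is $W\sqcup\{e\}$, the elements $y_1,\ldots,y_{N-1}$ lie in $L(W)_R$, and $y_N=t\act e$ with $t\in T(W)_R$. Moreover, if $q_\sigma e$ is the part of $y_\sigma$ which ends in $e$, then $q_1\in T(W)_R$ is not in the $\F$-span of the $q_\sigma$ with $\sigma\neq1$.

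For $N=1$ take $y_1=e$. For the inductive step, apply Theorem \ref{mean} to $W$ and the span of the $q_\sigma$, obtaining $\rho$ and $v$ with $\rho(W)v=0$. Extend $\rho$ by $\rho(e)=e$, choose a new letter $e'$, and put
$$y_i'=\rho(y_i)\quad(i\leq N),\qquad y'_{N+1}=v\act e'.$$
For $i\leq N-1$ we have $[y'_i,y'_{N+1}]=(y'_iv)\act e'=0$. A product $y'_\sigma$ contains words ending in $e'$ only when $\sigma$ fixes $N+1$. In that case its part ending in $ee'$ is $\ve(v)\rho(q_\sigma)ee'$, because $v$ does not involve $e$. Theorem \ref{mean} b) completes the induction.

In particular, $y_1\cdots y_N$ is not in the span of the other $y_\sigma$. Apply the second version of Theorem \ref{mean} to the whole alphabet and the span of the $y_\sigma$, and replace $y_i$ by $\rho(y_i)$. Now $vy_i=0$, and $\ve(v)y_1\cdots y_N$ is not in the span of the other $\ve(v)y_\sigma$. This gives $\Phi$.
\end{proof}

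Next we need a coherent way to cut an interval. A \emph{composition} of $N$ is a sequence of positive integers with sum $N$. Let $d_j$ add the parts in positions $j$ and $j+1$.

\begin{lem}\label{cut}
Let $N=2^{w-1}$. For $1\leq m\leq w$ there is an integral linear combination $P_m$ of compositions of $N$ with $m$ parts, such that $P_1=(N)$ and $d_jP_m=P_{m-1}$ for $1\leq j<m$. In particular, the coefficients of $P_m$ have sum $1$.
\end{lem}
\begin{proof}
We arrange by induction that all parts in $P_m$ are at least $c=2^{w-m}$. Let $s_j$ replace the $j$-th part $a$ by the two parts $a-c,\,c$. Then $d_js_j=\mathrm{id}$, and for $i<j$ we have $d_is_j=s_{j-1}d_i$ and $d_id_j=d_{j-1}d_i$. Put
$$Q_0=0,\qquad Q_j=Q_{j-1}+s_j(P_{m-1}-d_jQ_{j-1})\quad(1\leq j<m).$$
Every part which gets split is at least $2c$, so all parts in $Q_j$ are at least $c$. Clearly $d_jQ_j=P_{m-1}$. For $i<j$, induction on $j$ gives
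$$d_iQ_j=P_{m-1}+s_{j-1}(P_{m-2}-d_{j-1}P_{m-1})=P_{m-1}.$$
Take $P_m=Q_{m-1}$.
\end{proof}

Let $\mathcal L^n_m$ be the part of $L(z_0,\ldots,z_{n-1})^{\ot(m+1)}$ in which each letter occurs exactly once. For a tensor $u=u_0\ot\ldots\ot u_m$, indices $i<j$, and a permutation $\sigma$ of $\{1,\ldots,m\}$, write
$$b_{ij}u=u_0\ot\ldots\ot[u_i,u_j]\ot\ldots\ot\widehat{u_j}\ot\ldots\ot u_m,\qquad u^\sigma=u_0u_{\sigma(1)}\cdots u_{\sigma(m)}.$$
Let $\tr$ be the linear form equal to $1$ on the cyclic rotations of $z_0z_1\cdots z_{n-1}$ and to $0$ on all other words.

\begin{theorem}\label{arcs}
For every $w\geq1$ there is $n_0\geq2$ such that, for $n\geq n_0$, there are tensors $U_m\in\mathcal L^n_m$ $(1\leq m\leq w)$, with $z_0$ in the factor numbered $0$, satisfying

a) $b_{ij}U_m=\nu^m_{ij}U_{m-1}$ for $0\leq i<j\leq m$, where $U_0=0$;

b) $\tr(\pi U_m^\sigma)=\delta_{\pi,1}\delta_{\sigma,1}$ for all $\sigma\in\Sy_m$ and all permutations $\pi$ of the letters $z_{n_0},\ldots,z_{n-1}$.
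\end{theorem}
\begin{proof}
Apply Lemma \ref{path} with $N=2^{w-1}$. For $0\leq i<j\leq N$ put
$$Y_{ij}=[y_{i+1},[y_{i+2},\ldots,y_j]\ldots].$$
The commutation relations and the Jacobi identity give
\begin{equation}\label{Y}
[Y_{ij},Y_{jk}]=Y_{ik},\qquad[Y_{ij},Y_{kl}]=0\quad(j<k).
\end{equation}
To a composition with partial sums $0=i_0<\ldots<i_m=N$ associate the tensor $Y_{i_0i_1}\ot\ldots\ot Y_{i_{m-1}i_m}$, taken over $R$. Let $Y(P_m)$ be the resulting linear combination. With a new letter $e$, define
$$\widetilde U_m=v\act\big(e\ot Y(P_m)\big).$$

\emph{Brackets.} The maps $b_{ij}$ commute with $\act$. For $i\geq1$, relation a) for $\widetilde U_m$ therefore follows from (\ref{Y}) and Lemma \ref{cut}. For $i=0$, consider one term $Y^1\ot\ldots\ot Y^m$ of $Y(P_m)$. Since $vY^j=0$,
$$v\act\Big(Y^j\act\big(e\ot Y^1\ot\ldots\ot\widehat{Y^j}\ot\ldots\ot Y^m\big)\Big)=0.$$
By (\ref{Y}), $Y^j$ acts only on $e$, $Y^{j-1}$ and $Y^{j+1}$. Summing over the terms, we find
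$$b_{0j}\widetilde U_m=v\act\big(e\ot Y(d_jP_m)\big)-v\act\big(e\ot Y(d_{j-1}P_m)\big),$$
where the first term is absent for $j=m$ and the second for $j=1$. This is $\nu^m_{0j}\widetilde U_{m-1}$.

\emph{Traces.} On elements of degree one in $e$, define $\Psi(\alpha e\beta)=\Phi(\beta\alpha)$. This form vanishes on commutators, so $\Psi(v\act f)=\Psi(\ve(v)f)$. In the formal expansion of $Y^{\sigma(1)}\cdots Y^{\sigma(m)}$, the product $y_1\cdots y_N$ has coefficient $\delta_{\sigma,1}$. Hence
\begin{equation}\label{Psi}
\Psi(\widetilde U_m^\sigma)=\delta_{\sigma,1}.
\end{equation}

\emph{Polarization.} Only finitely many words $\omega$ in $V$ matter in (\ref{Psi}), and all are nonempty. Choose $n_0$ larger than their lengths. For each such word $\omega=\omega_1\cdots\omega_l$, let $\lambda_\omega:R\to\F$ be the linear form $r\mapsto\Phi(\omega\ot r)$. Define a substitution $\kappa_\omega$ by
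$$e\mapsto z_0,\qquad a\mapsto\sum_{i:\,\omega_i=a}\tilde z_i\quad(a\in V),$$
where $\tilde z_i=z_i$ for $i<l$ and $\tilde z_l=[\ldots[z_l,z_{l+1}],\ldots,z_{n-1}]$. The only word of $\tilde z_l$ beginning with $z_l$ is $z_l\cdots z_{n-1}$. So, for every word $\omega'$ in $V$, the coefficient of $z_1\cdots z_{n-1}$ in $\pi\kappa_\omega(\omega')$ is $\delta_{\pi,1}\delta_{\omega,\omega'}$.

Let $U_m$ be the multilinear part of $\sum_\omega(\kappa_\omega^{\ot(m+1)}\ot\lambda_\omega)\widetilde U_m$. These operations commute with the $b_{ij}$, which proves a). They also give $\tr(\pi U^\sigma_m)=\delta_{\pi,1}\Psi(\widetilde U^\sigma_m)$, which proves b).
\end{proof}

\begin{example}\label{jac}
For $w=1$ and $n=3$, the Jacobi identity provides
$$U_1=[z_0,z_1]\ot z_2-[z_0,z_2]\ot z_1-z_0\ot[z_1,z_2].$$
\end{example}

\section{Proofs of Theorem \ref{A} and Theorem \ref{B}}\label{s4}

Let $G$ be a covariant functor from nonempty finite sets to cochain complexes, and put $[m]=\{0,\ldots,m\}$. Let $f_{ij}:G[m]\to G[m-1]$ be induced by the map which merges $j$ into $i$ and keeps the order of the elements other than $j$. We define two double complexes. In both, $G^r[m]$ has total degree $r-m$, and total complexes are direct sums.

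The \emph{Hochschild complex} is
$$C_m(G)=G[m],\qquad b=\sum_{i<j}(-1)^{j+1}\nu^m_{ij}f_{ij}.$$
This is the usual alternating sum of the faces $f_{01},\ldots,f_{m-1,m},f_{0m}$. It vanishes on $C_1$, so $C=C_0\oplus\Cb$, where $\Cb$ consists of the columns $m\geq1$. Let $\Cb_{\leq w}$ be the subcomplex of the columns $1\leq m\leq w$.

The \emph{Chevalley--Eilenberg complex} is
$$K^n_m(G)=(\mathcal L^n_m\ot G[m]\ot\mathrm{sgn})_{\Sy_{m+1}},\qquad\partial(u\ot a)=\sum_{i<j}(-1)^{j+1}b_{ij}u\ot f_{ij}a.$$
It is a direct sum indexed by the partitions of the $n$ letters into $m+1$ blocks, and $\Sy_n$ acts on it by permuting the letters. Both constructions preserve quasi-isomorphisms in $G$.

Define $\tau_n:K^n\to C$ on representatives with $z_0$ in the factor numbered $0$ by
$$\tau_n(u\ot a)=\sum_{\sigma\in\Sy_m}\mathrm{sgn}(\sigma)\tr(u^\sigma)\,\sigma^{-1}a.$$
This is a form of the Loday--Quillen--Tsygan trace. It is a chain map, being the antisymmetrization from Lie chains to Hochschild chains \cite[\S1.3]{Lo}, followed by the trace of the product, which is compatible with all the faces. For $n\geq2$ it takes values in $\Cb$, since $\tr$ vanishes on commutators.

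\begin{prop}\label{split}
Let $w$ and $n\geq n_0$ be as in Theorem \ref{arcs}. There is a map of double complexes $s:\Cb_{\leq w}(G)\to K^n(G)$, natural in $G$, such that $\tau_ns$ is the inclusion into $\Cb(G)$, and $\tau_n\pi s=0$ for $1\neq\pi\in\Sy_{n-n_0}$.
\end{prop}
\begin{proof}
Put $s(a)=U_m\ot a$ for $a\in G[m]$. Part a) of Theorem \ref{arcs} says that $\partial s=sb$. Part b) gives the other assertions.
\end{proof}

For the rest of this section let $G(S)=C^*(X^S)$, the normalized singular cochains. Let $Z^n\subset C^*(X^n)$ consist of the cochains which vanish on each diagonal. The diagonals are subpolyhedra, so $Z^n$ computes $H^*(X^n,D_n)$. The next lemma is well known in various forms \cite{BG,Ge,Kn}.

\begin{lem}\label{model}
The map $a\mapsto z_0\ot\ldots\ot z_{n-1}\ot a$ from $Z^n$ to $K^n$ induces an isomorphism $H^{k+n-1}(X^n,D_n)\cong H^k(K^n)$. It is equivariant up to the sign character.
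\end{lem}
\begin{proof}
Fix the cochain degree. Then $(K^n,\partial)$ is a product over the nondegenerate singular simplices of $X^n$ in that degree. Such a simplex is an $n$-tuple of simplices of $X$; group its equal entries into blocks. The corresponding factor is the tensor product, over the blocks, of the multilinear Chevalley--Eilenberg complexes of the free Lie algebras on those blocks.

The homology of a free Lie algebra in positive degrees is spanned by its generators. So the factor is acyclic unless all the blocks are singletons. The remaining factors form $Z^n$.
\end{proof}

Pulling back along $\Delta^m\times LX\to X^{m+1}$ and taking the slant product with $\Delta^m$ defines, with the usual signs, a natural chain map $J:C(G)\to C^*(LX)$. For a simply connected finite complex it is a quasi-isomorphism \cite{An,J}. On $C_0$ it is induced by evaluation at $0$, and the cochains in $J(\Cb)$ vanish on the constant loops. Therefore
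$$J:H^k(\Cb)\cong H^k(LX,X).$$
On $Z^n$ the map $\tau_n$ is the inclusion into $C_{n-1}$. It follows that $J\tau_n$ is the transpose of $\iota_n$ up to sign, and we use this equality to fix the sign of $\iota_n$.

Let $\Nb\subset\Cb$ be the normalized subcomplex, the common kernel of all the faces except the first. The inclusion is a quasi-isomorphism. The column $m$ of $\Nb$ has cohomology $H^*(X)\ot\widetilde H^*(X)^{\ot m}$, which lies in total degrees at least $m$. Hence
\begin{equation}\label{trunc}
J:H^k(\Nb_{\leq w})\cong H^k(LX,X)\qquad(w\geq k).
\end{equation}

\begin{proof}[Proof of Theorem \ref{A}]
Take $w=\max(k,1)$ and restrict $s$ to $\Nb_{\leq w}$. By Lemma \ref{model} and (\ref{trunc}), its transpose is a natural map
$$r:H_{k+n-1}(X^n,D_n)\to H_k(LX,X).$$
Proposition \ref{split} gives $r(\pi\cdot\iota_n\gamma)=\delta_{\pi,1}\gamma$. The required left inverse is $c\mapsto\sum_\pi\pi\ot r(\pi^{-1}c)$.
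\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
A tensor $u=u_0\ot\ldots\ot u_m\in\mathcal L^n_m$ defines a chain map $\theta_u:K^{m+1}\to K^n$ by the substitution $z_i\mapsto u_i$. We extend this linearly in $u$. Let $\theta_{ij}:K^{n-1}\to K^n$ correspond to $b_{ij}(z_0\ot\ldots\ot z_{n-1})$.

Regard a cocycle $a\in Z^{n-1}$ as a cochain on the diagonal $\{x_i=x_j\}$, and extend it by zero to a cochain $\tilde a$ on $X^n$. The total differential of $z_0\ot\ldots\ot z_{n-1}\ot\tilde a$ shows that $\theta_{ij}a$ is cohomologous to $\pm\delta\tilde a$. Thus $\theta_{ij}$ is the transpose of $\partial_{ij}$ up to sign, and this fixes the sign of $\partial_{ij}$.

On multilinear words we have
\begin{equation}\label{trtheta}
\tr\circ\,\theta_{ij}=\nu^{n-1}_{ij}\tr.
\end{equation}
So $\tau_n\theta_{ij}=\nu_{ij}^{n-1}\tau_{n-1}$, and the sequence $(\iota_n\gamma)$ satisfies the stated relations. It determines $\gamma$ by Theorem \ref{A}.

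Conversely, let $(c_n)$ satisfy the relations, and view $c_n$ as a linear form on $H^k(K^n)$. For $m\geq1$ and $u\in\mathcal L^n_m$ with $z_0$ in the factor numbered $0$, we claim that
$$c_n\circ\theta_u=\sum_{\sigma\in\Sy_m}\tr(u^\sigma)\,c_{m+1}\circ\sigma^{-1}.$$
We may assume that $u$ is a tensor of Lie monomials. If $n=m+1$, then $\theta_u$ is a permutation and the claim is immediate. Otherwise $u$ contains a bracket of two letters, so $u=\pm\theta_{ij}(u')$ and $\theta_u=\pm\theta_{ij}\theta_{u'}$. The claim follows by induction on $n$ from (\ref{trtheta}).

Now fix $w\geq k$ and take $n$ large. For $u=U_m$, the claim reads $c_n\circ\theta_{U_m}=c_{m+1}$. On the subcomplex $Z^{m+1}$ we have $\theta_{U_m}=s\tau_{m+1}$, and $\tau_{m+1}$ maps this subcomplex into $\Nb_{\leq w}$. By (\ref{trunc}), the form $c_n\circ s$ defines a class $\gamma_w\in H_k(LX,X)$, and
$$\iota_{m+1}(\gamma_w)=c_{m+1}\qquad(1\leq m\leq w).$$
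Since $\iota_{m+1}$ is injective for large $m$, the classes $\gamma_w$ are eventually constant. Their common value maps to $(c_n)$.
\end{proof}

\section{The Kri\v{z} model and formality}\label{s5}

In this section $\F=\Q$. A commutative differential graded algebra $A$ defines a functor $G(S)=A^{\ot S}$, and we write $K^n(A)$ and $C(A)$ for its complexes. The second is the ordinary Hochschild complex of $A$.

Let $A$ be the algebra of polynomial forms on $M$, and $H$ its cohomology. The maps $A^{\ot S}\to A_{PL}(M^S)\to C^*(M^S)$ are natural quasi-isomorphisms. Lemma \ref{model} and Poincar\'e duality give
\begin{equation}\label{dual1}
H^k(K^n(A))^\vee\cong H^{(d-1)n+1-k}(F(M,n)).
\end{equation}

We also use the known duality between $K^n(H)$ and the Kri\v{z} model \cite{FT,Id}. The monomials of $E(M,n)$ whose forest has a given set of components span a tensor product, with one factor for each component. That factor is $H$ tensored with the top part of an Arnold algebra, and it is dual to $H$ tensored with the multilinear Lie words. The diagonal class is dual to the product of $H$. Thus $E_q(M,n)$ is dual to $K^n_{n-1-q}(H)$, compatibly with the differentials and, up to a sign character, with $\Sy_n$. In particular,
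\begin{equation}\label{dual2}
H^k(K^n(H))^\vee\cong H^{(d-1)n+1-k}(E(M,n)).
\end{equation}

\begin{proof}[Proof of Proposition \ref{C}]
Apply Proposition \ref{split} to $H$ with $w=p$. The equivariant map $c\mapsto\sum_\pi\pi\ot\tau_n(\pi^{-1}c)$ sends the homology of $K^n(H)$ in column $p$ onto $\Q[\Sy_{n-n_0}]\ot HH_p(H)$. By Poincar\'e duality, the part of $HH_p(H)$ of internal degree $d-j$ is dual to $HH^{p,j}(H,H)$. Now take duals. The corresponding total degree in $E_q$ is $q(d-1)+(p+1)d-(d-j)$.
\end{proof}

\begin{example}
Let $M=\C P^m$, so that $H=\Q[x]/(x^{m+1})$. The derivations $x^{i+1}\partial_x$, $0\leq i<m$, form a basis of $HH^{1,*}(H,H)$. By Example \ref{jac} they are already visible for $n=3$, where they give nonzero classes in the degrees $4m-1+2i$. Compare the computation of $H^*(F(\C P^m,3))$ in \cite{AB}.
\end{example}

Filter $K^n(A)$ and $C(A)$ by columns. The first pages of the spectral sequences are $K^n(H)$ and $C(H)$. We say that such a spectral sequence \emph{degenerates} if $d_r=0$ for all $r\geq2$. The next lemma combines Poincar\'e duality with the Euler derivation criterion for formality, for which see Manetti \cite{Ma} and Melani--Rubi\'o \cite{MR}.

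\begin{lem}\label{euler}
If the spectral sequence of $C(A)$ degenerates, then $M$ is formal.
\end{lem}
\begin{proof}
The linear dual of $C(A)$ is the Hochschild cochain complex $C^*(A,A^\vee)$, whose spectral sequence therefore degenerates. The pairing $(a,b)\mapsto\int_Mab$ gives a quasi-isomorphism of bimodules from $A$ to a shift of $A^\vee$. Hence the spectral sequence of $C^*(A,A)$, with second page $HH^{*,*}(H,H)$, degenerates as well. It can be computed from any strictly unital minimal $A_\infty$-model $(H,m_2,m_3,\ldots)$ of $A$.

Suppose that $r\geq3$ and $m_i=0$ for $2<i<r$. Then $d_{r-1}$ is the Gerstenhaber bracket with the cocycle $m_r$. For the derivation $\eta(a)=\deg(a)\,a$ we have $[\eta,m_r]=(2-r)m_r$. Since $d_{r-1}\eta=0$, the cocycle $m_r$ is the coboundary of a normalized cochain. It can be removed by an $A_\infty$-isomorphism whose only components are the identity and a map of arity $r-1$.

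Repeat this for $r=3,4,\ldots$. The composite stabilizes in each arity, so $A$ is formal as an associative algebra. In characteristic zero, a commutative differential graded algebra which is formal as an associative algebra is formal as a commutative one, by Saleh \cite{Sa}; see also \cite{CPRW}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
If $M$ is formal, then $K^n(A)$ and $K^n(H)$ are quasi-isomorphic, and b) follows from (\ref{dual1}) and (\ref{dual2}). Clearly b) implies c).

Assume c). For infinitely many $n$, the second page and the limit of the spectral sequence of $K^n(A)$ have the same finite dimension, so this spectral sequence degenerates.

Let $r\geq2$, and let $x$ be a class in column $m\geq1$ on the page $r$ of $C(A)$. It is the image of a class $x'$ on the page $r$ of $\Cb_{\leq m}(A)$. Choose $n$ in c) large enough for Proposition \ref{split} with $w=m$. Then
$$d_rx=d_r(\tau_nsx')=\tau_nd_r(sx')=0.$$
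The column $m=0$ supports no differentials. So the spectral sequence of $C(A)$ degenerates, and Lemma \ref{euler} gives a).
\end{proof}

\section{An example: $F(\Sigma_g,n)$}\label{s6}

Let $\Gamma=\pi_1(\Sigma_g)$, $g\geq2$. Suppose that an orientation preserving diffeomorphism $\varphi$ acts trivially on $H^{n+1}(F(\Sigma_g,n);\Q)$ for infinitely many $n$. We have to show that $\varphi$ is isotopic to the identity.

\begin{lem}\label{hol}
Let $B=\C\oplus B_+$ be a finite dimensional algebra with $B_+$ a nilpotent ideal, let $f:B\to\C$ be a linear form vanishing on commutators, and let $\rho:\Gamma\to1+B_+$ be a homomorphism. Then $f(\rho(\varphi\gamma))=f(\rho(\gamma))$ for every loop $\gamma$.
\end{lem}
\begin{proof}
Let $A$ be the complex de Rham algebra of $\Sigma_g$. As in (\ref{dual1}), $H^0(K^n(A))$ is dual to $H^{n+1}(F(\Sigma_g,n);\C)$, compatibly with $\varphi$. By Proposition \ref{split}, every class of $H^0(\Cb(A))$ lies in the image of $\tau_n$ for all large $n$. So $\varphi$ acts trivially on $H^0(\Cb(A))$.

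Chen's iterated integrals \cite{Ch} map this space equivariantly to the functions on free homotopy classes of loops. The group $1+B_+$ is contractible, so $\rho$ is the holonomy of a flat connection $\omega\in A^1\ot B_+$ on the trivial bundle. With the usual signs, the finite sum $\sum_{m\geq1}f(1\ot\omega^{\ot m})$ is a Hochschild cycle; here the coefficients are multiplied in $B$. Its iterated integral is the function $\gamma\mapsto f(\rho(\gamma)-1)$, which is therefore fixed by $\varphi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{E}]
Taking $B=\C[t]/(t^2)$ in Lemma \ref{hol}, we see that $\varphi$ acts trivially on $H_1(\Sigma_g)$.

The variety $\mathrm{Hom}(\Gamma,SL_2(\C))$ is irreducible \cite{RBC}. Let $\mathcal O$ be its coordinate ring, $\mathfrak m$ the ideal of the trivial representation, and $\rho:\Gamma\to SL_2(\mathcal O)$ the universal representation. Apply Lemma \ref{hol} with $B_+$ the $2\times2$ matrices over $\mathfrak m/\mathfrak m^k$. It shows that the traces of $\rho(\varphi\gamma)$ and $\rho(\gamma)$ agree modulo $\mathfrak m^k$ for every $k$. By Krull's intersection theorem they are equal.

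Fuchsian representations lift to $SL_2(\mathbb R)$. Hence $\varphi$ preserves the marked length spectrum of every hyperbolic metric, and it acts trivially on Teichm\"uller space. The only nontrivial mapping class with this property is the hyperelliptic involution in genus two \cite[Chapter 12]{FaM}. That class acts by $-1$ on $H_1(\Sigma_2)$, so $\varphi$ is isotopic to the identity.
\end{proof}

\end{document}
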